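\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lessapprox}\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}\newcommand{\ld}{\lambda}\newcommand{\dl}{\delta}
\newcommand{\muu}{\vec\mu}\newcommand{\rhoo}{\vec\rho}\newcommand{\dt}{\partial_t}
\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\ind}{\mathbf 1}
\newcommand{\cD}{\mathcal D}\newcommand{\cA}{\mathcal A}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cK}{\mathcal K}\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
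\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Gibbs dynamics at arbitrary coupling]{Global Gibbs dynamics for the three-dimensional Schr\"odinger-wave system at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular Gibbs measure of the Schr\"odinger-wave (Yukawa) system on $\T^3$ has a phase transition: it can be normalized at weak coupling but not at strong coupling. We prove that the transition does not lead to finite-time collapse. For every coupling constant, the truncated flows converge to a global flow which grows at most polynomially and preserves the Gibbs measure, whether or not this measure is finite. The global bound rests on a metric entropy estimate: the Schr\"odinger propagators that the wave can generate are too few for any of them to focus the Gaussian free field into a soliton.
\end{abstract}
\maketitle
\tableofcontents

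\section{Introduction}

\subsection{Dynamics across the phase transition}
The subject of this paper is the renormalized Schr\"odinger-wave system on $\T^3=(\R/2\pi\mathbb Z)^3$,
\begin{equation}\label{SW}
i\dt u=Hu+\ld wu,\qquad \dt^2w+Hw=-\ld :\!|u|^2\!:,\qquad H=1-\Delta,
\end{equation}
with $u$ complex, $w$ real and $\ld\in\R$. Its Gibbs measure is formally $e^{-\mathcal E}\,du\,dw\,dv$, where $v=\dt w$ and
\[
\mathcal E=\|u\|_{H^1}^2+\tfrac12\|w\|_{H^1}^2+\tfrac12\|v\|_{L^2}^2+\ld\int w:\!|u|^2\!:dx .
\]
The energy has no lower bound. Following Lebowitz, Rose and Speer \cite{LRS}, one therefore restricts the conserved mass $\int:\!|u|^2\!:$. On $\T^2$ the restricted measure is finite and invariant \cite{S1}; see \cite{B94b} for the Zakharov system on $\T$.

On $\T^3$, Seong \cite{S2} found a phase transition. For small $|\ld|$ the restricted measure is a probability measure, singular with respect to the free field. For large $|\ld|$ it cannot be normalized. He left the dynamics as an open problem, posed at weak coupling. At strong coupling there is a further obstacle. Bourgain's invariant measure argument \cite{B94a} needs a finite measure, and the divergence is caused by concentrating profiles, so it might be the static sign of a collapse. We show that no collapse occurs in finite time. Informally, our result is as follows; the precise version is Theorem \ref{main}.

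\begin{theorem}
For every $\ld\in\R$, the system \eqref{SW} has a global flow, defined almost everywhere for its Gibbs measure as the limit of the truncated flows. This flow preserves the Gibbs measure on both sides of the phase transition.
\end{theorem}

\subsection{Main results}
Let $\muu$ be the law of an independent triple $\xi=(u_0,\zeta_0,v_0)$ consisting of a complex and a real Gaussian free field with covariance $H^{-1}$, and a real white noise. Let $\pi_N$ be the projection onto the frequency cube $[-N,N]^3$, and set
\[
\varrho_N(u)=\pi_N\big(|\pi_Nu|^2-\E|\pi_Nu_0|^2\big),\qquad Q_N(u)=\|\varrho_N(u)\|_{H^{-1}}^2-\E\|\varrho_N(u_0)\|_{H^{-1}}^2 .
\]
By the usual Wiener chaos computations, $\varrho_N(u_0)\to\varrho(u_0)=\,:\!|u_0|^2\!:$ in $L^2(\muu;\mathcal C^{-1-\ep})$ and $Q_N(u_0)\to Q(u_0)$ in $L^2(\muu)$. The Fourier coefficients of $\varrho_N(u_0)$ also converge almost surely, by martingale convergence. The truncated system, posed on the range of $\pi_N$, is
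\begin{equation}\label{SWN}
i\dt u=Hu+\ld\pi_N(wu),\qquad \dt^2w+Hw=-\ld\varrho_N(u).
\end{equation}
It is globally solvable since it conserves $\|u\|_{L^2}$. We let the remaining modes evolve linearly.

Define $\cT_N(u,\zeta,v)=(u,\zeta-\ld H^{-1}\varrho_N(u),v)$, and define $\cT$ in the same way with $\varrho$. Let $\Psi^N_t$ be the flow of \eqref{SWN} in the coordinates $(u,\zeta,v)$. Completing the square in $w$ and applying Liouville's theorem, we see that $\Psi^N_t$ preserves $e^{\ld^2Q_N/2}\muu$. Accordingly, the Gibbs measure is the $\sigma$-finite measure
\[
\rhoo=\cT_\#\big(e^{\ld^2Q/2}\muu\big),\qquad\text{with cutoff version}\quad \rhoo_K=\ind_{\{|\int\varrho(u)|\le K\}}\,\rhoo .
\]
Write $\mathcal H^s=H^s\times H^s\times H^{s-1}$.

\begin{theorem}\label{main}
Let $\ld\in\R$ and $s<-\frac12$.
\begin{itemize}
\item[(i)] For every $T>0$, the solution $(u,w,\dt w)$ of \eqref{SWN} with data $\pi_N\cT_N\xi$ converges in $\muu$-probability in $C([-T,T];\mathcal H^s)$ as $N\to\infty$. The limit $\Phi_t(\cT\xi)$ almost surely solves \eqref{SW} in the sense of distributions, with data $\cT\xi$.
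\item[(ii)] There is $A=A(s)$ such that $\sup_{t\in\R}\jb t^{-A}\|\Phi_t\|_{\mathcal H^s}<\infty$, $\rhoo$-almost everywhere.
\item[(iii)] For all $t,t'\in\R$ we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere. Each $\Phi_t$ preserves $\rhoo$ and every $\rhoo_K$.
\end{itemize}
\end{theorem}

In (i), the nonlinearities are the limits in $\cT_\#\muu$-measure of their truncations. They are defined along the flow by (iii).

\begin{remark}
Up to the conventions for $\ld$ and for real or complex $u$, the truncated measures of \cite{S2} are the normalizations of $(\cT_N)_\#(\ind_{\{|\int\varrho_N|\le K\}}e^{\ld^2Q_N/2}\muu)$. The transition found there concerns the total mass of $\rhoo_K$, which plays no role in our proof. Whether solutions concentrate as $t\to\infty$ at strong coupling remains open.
\end{remark}

We explain the idea. A soliton of width $m^{-1}$ has amplitude $m^2$ and mass $m$. It increases $Q$ by about $m^3$, at a Gaussian cost of about $m^3$. This balance is the origin of the transition, and it shows that invariance alone cannot exclude solitons. It does give partial control. Until a soliton of scale $m$ appears, the solution stays within Cameron--Martin distance about $m^{3/2}$ of a typical Gaussian sample.

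Now $u(t)$ is the image of $u_0$ under a unitary propagator determined by $w$. A fixed unitary operator does not focus the free field. To gather mass $m$, the operator must be chosen, depending on $u_0$, from a family of metric entropy about $m^3$. We prove that the available family has entropy at most $m^{3-c}$. The gain comes from the wave being slower than the particles by a factor $m$.

\subsection{Motivation and comments on the literature}

\subsubsection{Gibbs dynamics in three dimensions}
For the Hartree equation, Bourgain \cite{B97} treated potentials smoother than Coulomb. Deng, Nahmod and Yue \cite{DNY} treated much rougher ones in the defocusing case. Both works exploit the unitarity of the flow in a low-frequency potential, as we do in Section \ref{S4}. Flows preserving singular Gibbs measures were constructed for wave equations in \cite{Br,BDNY,OOT1,OOT2}. For the focusing Coulomb and $\Phi^3_3$ models, which have a transition of the same type, the dynamics in \cite{OOT1,OOT2} is constructed in the normalizable phase. Our comparison with Cameron--Martin shifts of the free field is in the spirit of these works.

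\subsubsection{Global solutions without an invariant probability measure}
On $\R^3$, the conservation of mass gives global well-posedness of the unrenormalized system for $u\in L^2$ \cite{CHT,Pe}. Gibbs data have infinite mass. Random data results based on energy estimates or on the high-low method, such as \cite{BT,CO}, control a remainder through a coercive quantity. We use an entropy count instead. It resembles the thermodynamic principle that the work extracted by feedback is limited by the information acquired \cite{SU}. Young integration in the interaction picture is used as in \cite{CG}, and the trace in Subsection \ref{ss:low} is the linear response of a quasi-free gas, as in \cite{LS}.

\subsection{Organization of the paper}
Section \ref{S2} collects the deterministic and Gaussian tools. In Section \ref{S3} we prove global bounds for \eqref{SWN}, uniformly in $N$. In Section \ref{S4} we prove that the limit points are unique and deduce Theorem \ref{main}.

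\section{Notations and basic lemmas}\label{S2}

\subsection{Function spaces}
We normalize the measure of $\T^3$. We write $\|\cdot\|_q$ for the $L^q(\T^3)$-norm and $\|\cdot\|$ for the operator norm on $L^2$. Set $D=H^{1/2}$ and $S(t)=e^{-itH}$. The letters $J,K,L,M$ denote dyadic frequencies. The smooth projector $P_{\le L}$ has symbol $1$ on $\{|k|\le L\}$ and $0$ on $\{|k|\ge2L\}$, and $P_L=P_{\le L}-P_{\le L/2}$, with $P_1=P_{\le1}$. On every $L^q$, $1\le q\le\infty$, the operators $\pi_NP_L$ and $e^{itD}P_L$ have norms $O(\log^32L)$ and $O(\jb{tL}^C)$ respectively.

We fix $\kappa=10^{-3}$, an absolute constant $\gamma\ll\kappa$, and $a=\gamma/1000$. We then take $\ep>0$ sufficiently small and $m$ sufficiently large, and put
\[
T=m^\ep,\qquad \alpha=\tfrac12+\ep,\qquad p=1/\ep .
\]
The notation $X\la Y$ means $X\le C_{\ep,\ld}\,\Lambda^{C\ep}\,Y$. Here $C$ is absolute, and $\Lambda$ is the product of $m$, the frequencies in the formula, and $\dl^{-1}$ if a precision $\dl\le1$ is present.

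Dyadic intervals are those of $[0,T]$, and the dyadic times of level $j$ are the multiples of $2^{-j}T$. We write $I^+$ for the right half of $I$. The \emph{entropy} of a set at precision $\dl$ is the logarithm of the least number of $\dl$-balls that cover it. Finally, we fix a Schwartz function $\varphi$ with $\int\varphi=1$ and $\operatorname{supp}\widehat\varphi\subset[-\frac1{100},\frac1{100}]$, and set $\psi(r)=\ind_{r>0}-\int_{-\infty}^r\varphi$.

\subsection{On the Schr\"odinger equation with a potential}
For a function $f(t,x)$ and an interval $I$, let
\[
A_f(I)=\int_IS(-t)f(t)S(t)\,dt,\qquad \|f\|_X=\|A_f\|_X=m^2\sup_{|I|\le m^{-2}}(m^2|I|)^{-\alpha}\|A_f(I)\| .
\]
For a distribution $f$ we set $A_f=\sum_MA_{P_Mf}$.

\begin{lemma}\label{op}
\textup{(i)} We have $\|f\|_X\la\|f\|_{L^p_tL^\infty_x}$. If $f$ has frequencies $\les M$, then $\|f\|_X\la mM^{1/2}\|f\|_{L^p_tL^2_x}$.

\textup{(ii)} If $f$ has frequencies $|n|\ge M/2$, $K\le M/16$ and $|I|\le1$, then
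\[
\|A_f(I)P_{\le K}\|\la|I|^\alpha M^{-1}\sup_t\big(\|fP_{\le K}\|+M^{-1}\|(\dt f)P_{\le K}\|\big).
\]
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. If $z$ has frequencies in any cube of side $M$, then $\|S(t)z\|_{L^4([0,1]\times\T^3)}\les M^{1/4+\ep}\|z\|_2$ by \cite{B93}. Hence $\|A_f(I)\|\les M^{1/2+\ep}\|f\|_{L^2(I\times\T^3)}$. We use this for $|I|\ge(mM)^{-10}$, and Bernstein's inequality for shorter intervals.

For (ii), the function $r\mapsto R(t,r)=S(-t-r)f(t)S(t+r)P_{\le K}$ has time frequencies of size at least $M^2/8$. Therefore the $t$-derivative of $\int\psi(M^2r)R(t,r)\,dr$ is $-R(t,0)$, plus the same integral with $\dt f$ in place of $f$. This gives $\|A_f(I)P_{\le K}\|\les M^{-2}\sup\|fP_{\le K}\|+M^{-2}|I|\sup\|(\dt f)P_{\le K}\|$. Combine this with the bound $|I|\sup\|fP_{\le K}\|$.
\end{proof}

For real $w$ and $N\le\infty$, let $V_w$ be the unitary solution of $dV=-i\ld\,\pi_N\,dA_w\,\pi_NV$, $V(0)=1$. A solution of \eqref{SWN} satisfies $u(t)=S(t)V_w(t)u(0)$. Since $\alpha>\frac12$, this is a Young equation \cite{FH}, and we have the estimate
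\[
\Big\|\int_Iy\,dx-y(\min I)\,x(I)\Big\|\les_\ep|I|^{2\alpha}\|x\|_{\dot C^\alpha}\|y\|_{\dot C^\alpha}.
\]
Apply it on intervals of length $m^{-2-C\ep}$ and add the results, using unitarity. If $\|w\|_X,\|w'\|_X\la m^2$, we obtain on $[0,T]$
\begin{equation}\label{young}
\begin{gathered}
\|V_w(t)-V_w(t')\|\la(m^2|t-t'|)^\alpha,\qquad \Big\|\int_0^tV_{w'}^*\,dA\,V_w\Big\|\la\|A\|_X,\\
\|V_w-V_{w'}\|\la\|w-w'\|_X .
\end{gathered}
\end{equation}

\subsection{Tools from stochastic analysis}
We use Gaussian concentration, hypercontractivity, and the following standard facts, in which $\xi_i$ are standard Gaussian variables.
\begin{itemize}
\item If $\cD$ is the Cameron--Martin distance to a set $\cG$, then $\int e^{\cD^2/4}d\muu\le\muu(\cG)^{-1}$ \cite{Ma}.
\item For matrices $B_i$ of dimensions at most $d$, let $\sigma^2=\max(\|\sum B_i^*B_i\|,\|\sum B_iB_i^*\|)$. Then $\mathbb P(\|\sum\xi_iB_i\|>r\sigma)\les de^{-cr^2}$ \cite{Tr}.
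\item A Euclidean ball of radius $R$ has entropy $\les(R\,\E\|\xi\|_*/\dl)^2$ in any seminorm $\|\cdot\|_*$ (dual Sudakov inequality \cite{LT}).
\item A point in the convex hull of vectors of Euclidean norm $\le R$ lies within $Rk^{-1/2}$ of an average of $k$ of them (Maurey's lemma \cite{Ve}).
\item We have $|\jb{B\xi,\xi}-\tr B|\les r^{1/2}\|B\|_{HS}+r\|B\|$ with probability at least $1-2e^{-r}$ \cite{Ve}.
\end{itemize}

\begin{lemma}\label{gauss}
Let $\eta$ be supported on at most $(mM/\dl)^C$ disjoint time intervals and be independent on different intervals. On each of them assume that
\[
\eta=\operatorname{Re}\sum_{|n|\les M}c_n\xi_ne^{i(n\cdot x+\iota t\jb n)},\qquad |c_n|\les M^{-1},\quad \iota\in\{0,1\},
\]
with independent complex Gaussians $\xi_n$. The following bounds hold uniformly in $|I|\le1$, both in expectation and outside an event of probability $(mM)^{-10}$:
\begin{gather*}
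\|\eta\|_{L^\infty}+M^{-1}\|\dt\eta\|_{L^\infty}\la M^{1/2},\qquad
\|A_\eta(I)\|\la\min\big(|I|+|I|^{\frac12}M^{-\frac12},\,|I|^{\frac12}M^{-\frac16}\big),\\
\|A_\eta(I)(1-P_{\le L})\|\la|I|+|I|^{\frac12}L^{-\frac12}\qquad(\iota=0,\ L\gg M).
\end{gather*}
Here $\dt\eta$ is taken between the jumps. In particular,
\begin{equation}\label{GM}
\|\eta\|_X\la G_M:=\min\big(M^{1/2},\ 1+mM^{-1/2},\ mM^{-1/6}\big).
\end{equation}
\end{lemma}

\begin{proof}
The $L^\infty$ bounds are standard. On one interval $I$, the matrix variance of $A_\eta(I)$ is at most $CM^{-2}|I|^2\mathcal N(1/|I|)$, where
\[
\mathcal N(\Lambda)=\sup_{k,c,\pm}\#\{|n|\les M:\ |F(n)-c|\le\Lambda\},\qquad F(n)=|n+k|^2\pm\iota\jb n .
\]
Split dyadically in $|n+k|$, and fix two coordinates of $n$, leaving free the largest coordinate of $n+k$. This gives $\mathcal N(\Lambda)\les M^2+M\Lambda$, and $\mathcal N(\Lambda)\les M^2(1+\Lambda/L)$ if $\iota=0$ and $|k|\gtrsim L\gg M$.

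The Hessian of $F$ is at least the identity. So the lattice points with $c\le F\le c+\frac14$ in a plane $n_3=\text{const}$ are the vertices of a convex polygon of perimeter $O(M)$. Its edges are distinct lattice vectors, so it has $O(M^{2/3})$ vertices (Jarn\'ik's argument). Hence $\mathcal N(\Lambda)\les\Lambda M^{5/3}$. The resulting variance bounds are superadditive in $|I|$, and therefore extend to several independent intervals.

It remains to reduce to polynomially many matrices of polynomial size. By almost orthogonality we may restrict the input to a cube $k_0+[0,M)^3$. The matrix then depends on $k_0$ only through the integers $k_0\cdot n$, $|n|\les M$. Entries with $|k_0\cdot n|>Z:=(mM/\dl)^{C'}$ are negligible, by integration in time. The other entries are determined by a basis, chosen among the remaining $n$, of their span, and by the values of $k_0\cdot n$ on that basis. This leaves $O((M^3Z)^3)$ matrices. Take a union bound over them and over the dyadic intervals of length at least $1/Z$. Shorter intervals are covered by the $L^\infty$ bound.
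\end{proof}

For a profile $b(t,x)$ let $\cW b=D^{-1}\operatorname{Im}(e^{itD}b)$. Let $\mathbb B_M$ be the space of profiles that have frequencies in the support of $P_M$ and are constant on the dyadic intervals $[t_i,t_{i+1})$ of length $\nu=2^{-j}T$, where $\nu\ge(\dl/mM)^C$. We give it the Euclidean norm
\[
|b|^2=\|b(0)\|_2^2+\sum_{I\text{ dyadic},\ |I|>\nu}\|b(\min I^+)-b(\min I)\|_2^2 .
\]
Its standard Gaussian vector is $\xi=\xi_0+\sum_I\ind_{I^+}\xi_I$, with independent white noises $\xi_I$. Thus $\cW\xi$ is a sum of $j+1$ fields of the type in Lemma \ref{gauss}.

\begin{lemma}\label{code}
Let $\|\cdot\|_*$ be a seminorm with $\E\|\cW\xi\|_*\la G$. At precision $\dl$ in $\|\cW\cdot\|_*$:
\begin{itemize}
\item[(i)] the ball $\{|b|\le R\}$ has entropy $\la(RG/\dl)^2$;
\item[(ii)] the set of $b=\sum_i\ind_{[t_i,T]}e^{-it_iD}\beta_i\in\mathbb B_M$ with $\sum_i\|\beta_i\|_1\le R$ has entropy $\la1+RM^{3/2}G/\dl$.
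\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the dual Sudakov inequality. For (ii), sample $\beta_i$ at $O(M^3)$ points. This writes it as a combination of translates of the Dirichlet kernel of the support of $P_M$, with coefficients of $\ell^1$-norm $O(\|\beta_i\|_1)$. So $b/(CR)$ lies in the convex hull of $O(2^jM^3)$ vectors of norm $\la M^{3/2}$. Maurey's lemma with $k$ samples costs entropy $\la k$ and leaves a remainder of norm $\la RM^{3/2}k^{-1/2}$. Apply (i) to the remainder, with $k\sim1+RM^{3/2}G/\dl$.
\end{proof}

\section{Global bounds for the truncated dynamics}\label{S3}

In this section $N\ge m^2$, and all estimates are uniform in $N$.

\subsection{Distance to the Gaussian free field}
We begin with the bilinear operators of a normal form. Let $M\ge m$ and $L=\max(L_1,L_2)\gtrsim M$. Call the pair $(L_1,L_2)$ \emph{balanced} if $\min(L_1,L_2)>L/64$. Put $\ell=m^{-1}M^{3/4}L^{-7/4}$ for balanced pairs, and $\ell=L^{-2}\sim M^{-2}$ for the others. Define
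\begin{gather*}
\cR(r;u,u')=e^{-irD}P_M\pi_N\big(P_{L_1}S(r)u\cdot\overline{P_{L_2}S(r)u'}\big),\\
\bar\cR(u,u')=\int\ell^{-1}\varphi(r/\ell)\cR(r;u,u')\,dr,\qquad \Theta(u,u')=\int\psi(r/\ell)\cR(r;u,u')\,dr .
\end{gather*}
For unbalanced pairs $\bar\cR=0$, because $\cR$ has time frequencies of size at least $L^2/8$.

For a triple $(g,g',g'')$ in the range of $\pi_N$, put $\Xi=\pi_N(g'g)$ and
\[
F_M^{\rm th}=\sum_{\rm balanced}\big[\bar\cR(g,g)+\Theta(-i\ld\Xi,g)+\Theta(g,-i\ld\Xi)\big].
\]
Let $\cG$ be the closed set of triples such that, for all $t\in\R$, all $K,L$, and all $M\ge m$,
\begin{equation}\label{good}
\begin{gathered}
\|P_LS(t)g\|_\infty+\|P_Lg'\|_\infty+L^{-1}\|P_Lg''\|_\infty\le C_*L^{\frac12+\ep},\qquad |Q_N(g)|\le C_*,\\
\|P_L\varrho_N(g)\|_\infty+\|P_LS(t)\Xi\|_\infty\le C_*L^{1+\ep},\qquad \|e^{itD}F^{\rm th}_M\|_\infty\le C_*\jb t(mM)^{\frac12}M^\ep,\\
\big|\mathcal F\big(|g|^2-|P_{\le K}g|^2\big)(n)\big|\le C_*K^{-1/3}\quad\text{for }0<|n|\le K/8 .
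\end{gathered}
\end{equation}

We can choose $C_*$ independent of $m$ and $N$ so that $\muu(\cG)\ge\frac12$. Indeed, the fields in \eqref{good} are polynomial chaoses with translation invariant laws, so by hypercontractivity it suffices to bound their second moments in $L^2$. Only $F_M^{\rm th}$ needs comment. For a fixed output frequency $n$, the time frequency of $\cR$ is affine in the input frequency, with gradient $\pm2n$. Hence
\[
\E\|\bar\cR(g,g)\|_2^2\les M^3L^{-4}\cdot L^2(M\ell)^{-1}=mM^{5/4}L^{-1/4}.
\]
The $\Theta$ terms have size $\ell L^{3/2}=m^{-1}M^{3/4}L^{-1/4}$, up to logarithms. Both bounds are summable over $L\gtrsim M$.

Given a state $(u,w,v)$ in the range of $\pi_N$, let $\cD$ be the $H^1\times H^1\times L^2$ distance from $\cT_N^{-1}(u,w,v)$ to $\cG$. Choose a nearest point $(g,g',g'')$ measurably, and write
\[
u=g+h,\quad w=g'+\tilde h,\quad v=g''+h'',\quad \pi_N(wu)=\Xi+\Upsilon,\quad \Gamma=1+\cD^{2/3}/m .
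\]
The set of states without concentration is
\[
\cA_m=\Big\{\Big|\int\varrho_N(u)\Big|\le m,\quad \|P_Ku\|_\infty\le K^{2-a}\ \text{ for all }K\ge m\Big\}.
\]

\begin{lemma}\label{static}
Assume $|\int\varrho_N(u)|\le m$. Up to a factor $\Gamma^C$, we have
\begin{gather}
\|h\|_2\la m^{\frac12},\qquad \|h\|_{H^1}+L\|P_L\tilde h\|_2+\|h''\|_2\la m^{\frac32},\qquad \|P_L\Upsilon\|_2\la m^2(m+L)^{\frac12},\label{st1}\\
\|P_M\varrho_N(u)\|_1\la m+M,\qquad \|P_M\varrho_N(u)\|_\infty\la m^3M,\label{st2}\\
\big|\mathcal F\big(|u|^2-|P_{\le K}u|^2\big)(n)\big|\la m^3K^{-1/3}\qquad(0<|n|\le K/8).\label{st3}
\end{gather}
If $u\in\cA_m$, then $\frac{\ld^2}2Q_N(u)\le\cD^2/16+m^{3+C\ep}$.
\end{lemma}

\begin{proof}
Put $\bar m=m\Gamma$, so that $\cD\le\bar m^{3/2}$. Splitting at frequency $\bar m$ gives
\[
|\jb{g,h}|\les\bar m^{1/2+\ep}\|h\|_2+\bar m^{-1/2+\ep}\cD .
\]
The mass constraint then yields $\|h\|_2^2\les\bar m^{1+2\ep}$.

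Write $\varrho_N(u)=\varrho_N(g)+\pi_N(2\operatorname{Re}\bar gh+|h|^2)$. Up to factors $(\bar mM)^{C\ep}$, the Littlewood--Paley decomposition and the Bernstein and Sobolev inequalities give
\begin{gather*}
\|P_M(\bar gh)\|_2\les(\bar mM)^{1/2}+\bar m,\qquad \|P_M(\bar gh)\|_\infty\les\bar m^{3/2}M,\\
\||h|^2\|_{H^{-1}}\les\|h\|_2\|h\|_3\les\bar m^{3/2},\qquad \|P_M|h|^2\|_\infty\les M\|h\|_6^2\les\bar m^3M .
\end{gather*}
These imply \eqref{st2}. They also imply the bound on $\tilde h$, which is the Cameron--Martin part of $\zeta$ minus $\ld H^{-1}\varrho_N(u)$. Next, $\Upsilon=\pi_N(g'h+\tilde hg+\tilde hh)$. The first two products contribute $\bar m^{3/2}L^{1/2}$, and the last contributes $\|\tilde h\|_{H^{1-2\ep}}\|h\|_{H^{1/2+2\ep}}\les\bar m^{5/2+C\ep}$. In \eqref{st3}, both factors have frequency $\gtrsim K$, and we use \eqref{good} and \eqref{st1}.

The same expansion gives $Q_N(u)\les\bar m^{2+C\ep}+\|h\|_2^2\|h\|_3^2$. On $\cA_m$ we use $\|P_Kh\|_3\le\|P_Kh\|_\infty^{1/3}\|P_Kh\|_2^{2/3}$ above the frequency $K_0=m+\bar m^{1/2}$, and Bernstein's inequality below it. This gives $\|h\|_3\les K_0^{1/2}\bar m^{1/2+\ep}+K_0^{-a/3}\bar m$. Hence $Q_N(u)\les m\,\bar m^{2+4\ep}+\bar m^{3-a/4}$, and Young's inequality finishes the proof.
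\end{proof}

\subsection{Absence of concentration}
Fix $E=m^{3+C_0\ep}$ with $C_0$ large. A solution of \eqref{SWN} on $[0,\tau]\subset[0,T]$ is \emph{admissible} if $|\int\varrho_N(u)|\le m$ and
\[
\int_0^\tau e^{\cD(t)^2/8}dt\le e^E,\qquad \cD(t)^2\le8(E+2j)\quad\text{at all dyadic times $t\le\tau$ of level }j .
\]
Then $\|\Gamma\|_{L^q(0,\tau)}\les_qm^{C\ep}$ for every finite $q$. Consequently, fixed-time bounds that hold up to a factor $\Gamma^C$ hold without it in $L^p_t$, and also at dyadic times whose spacing is polynomial in the parameters. We use this convention from now on.

For the solution with data $\pi_N\cT_N\xi$, write
\[
w=\pi_Nw^0+\phi,\qquad w^0=\cos(tD)\zeta_0+D^{-1}\sin(tD)v_0 .
\]
The free wave $w^0$ is independent of $u_0$. We call it \emph{typical} if every $P_M\pi_Nw^0$ obeys the bounds of Lemma \ref{gauss}.

\begin{proposition}\label{global}
There is an event $\Omega_{N,m}$, with $\muu(\Omega_{N,m}^c)\les1/m$, on which $w^0$ is typical, the solution is admissible on $[0,T]$, and
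\begin{equation}\label{tail}
\sup_{t\le T}\|P_KS(t)V_w(t)P_L\pi_Nu_0\|_\infty\le C_{m,K}L^{-1/30}\quad\text{for all }K,L .
\end{equation}
Moreover, for $0\le t\le T$ and every measurable set $B$,
\begin{equation}\label{ac}
\muu(\Psi^N_t\in B)\les m^{-1}+e^{m^4}\muu(B)^{1/2}.
\end{equation}
\end{proposition}

The main ingredient is the following entropy bound, proved in Subsection \ref{ss:ent}.

\begin{proposition}\label{entropy}
\textup{(i)} The set of all $\phi$ arising from admissible solutions, over all $N\ge m^2$, has entropy $\la m^3\dl^{-18/5}$ in $X$. Here two functions are compared on the interval of definition of $\phi$.

\textup{(ii)} Let $\dl=m^{-\gamma/10}$. There is a deterministic set of at most $\exp(m^{3-\gamma/4})$ real functions $\tilde\phi$ with the following property. For every admissible solution with typical $w^0$, one of them satisfies $\sup_{t\le\tau}\|V_w(t)-V_{\pi_Nw^0+\tilde\phi}(t)\|\la\dl$.
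\end{proposition}

We shall also see in \eqref{wX} that $\|w\|_X\la m^2$ for such solutions, so that \eqref{young} applies.

\begin{proof}[Proof of Proposition \ref{global}]
Outside an event of probability $O(1/m)$, the wave $w^0$ is typical, $\pi_Nu_0\in\cA_m$, $Q_N(u_0)\ge-m$, and $\|P_Lu_0\|_2\la L^{1/2}$ for all $L$. Call this event $\Omega_0$. Let $\tau\le T$ be the largest time such that $u(t)\in\cA_m$ on $[0,\tau]$. For $F\ge0$, invariance and Lemma \ref{static} give
\begin{equation}\label{inv}
\int_{\Omega_0\cap\{t\le\tau\}}F(\Psi^N_t)\,d\muu\le e^{\ld^2m/2}\int_{\cA_m}Fe^{\ld^2Q_N/2}d\muu\le e^{E/3}\int Fe^{\cD^2/16}d\muu .
\end{equation}
Take $F=e^{\cD^2/8}$ and recall that $\int e^{\cD^2/4}d\muu\le2$. By Markov's inequality, the solution is admissible on $[0,\tau]$ outside a further event of probability $O(1/m)$.

Now condition on $w^0$. We have
\[
K^{-3/2}\big(P_KS(t)V_w(t)P_L\pi_Nu_0\big)(x)=\jb{P_L\pi_Nu_0,\,V_w(t)^*y_{K,t,x}},\qquad \|y_{K,t,x}\|_2\les1 .
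\]
By Proposition \ref{entropy} and \eqref{young}, every possible vector $V_w(t)^*y_{K,t,x}$ lies within $\la\dl$ of a finite set of bounded vectors that does not depend on $u_0$. Let $\mathrm{Ent}(\dl)$ be the logarithm of its cardinality; discretizing $(t,x)$ adds only $O(\log(mK/\dl))$. The pairing of $P_L\pi_Nu_0$ with a fixed bounded vector is Gaussian, with standard deviation $O(1/L)$. Thus, outside an event of probability $(mKL)^{-10}$,
\begin{equation}\label{demon}
K^{-3/2}\sup_{t\le\tau}\|P_KS(t)V_w(t)P_L\pi_Nu_0\|_\infty\la\dl L^{1/2}+L^{-1}\mathrm{Ent}(\dl)^{1/2}.
\end{equation}
We distinguish three ranges.
\begin{itemize}
\item If $L\le m^{1-\gamma/10}$, unitarity bounds the left-hand side by $L^{1/2}\le m^{1/2-\gamma/20}$.
\item If $m^{1-\gamma/10}<L\le m^{1+\gamma/10}$, Proposition \ref{entropy}(ii) bounds it by $m^{1/2-\gamma/40}$.
\item If $L>m^{1+\gamma/10}$, Proposition \ref{entropy}(i) with $\dl=(m/L)^{15/28}$ bounds it by $m^{1/2}(m/L)^{1/28}$.
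\end{itemize}
Summing over $L$, we obtain $\|P_Ku(t)\|_\infty\la K^{3/2}m^{1/2-\gamma/280}$ on $[0,\tau]$. For $K\ge m$ the resulting bound is at most $\frac12K^{2-a}$. By continuity and mass conservation, $\tau=T$. The third range gives \eqref{tail}. Finally, \eqref{ac} follows from \eqref{inv} with $F=\ind_B$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Structure of the wave component}
Write $\phi=\cW b$, where $b=e^{-itD}(\dt\phi+iD\phi)$. Then
\[
\dt b=-\ld e^{-itD}\varrho_N(u),\qquad b(0)=-i\ld D^{-1}\varrho_N(u_0).
\]

\begin{lemma}\label{struct}
For an admissible solution and $M\ge m$,
\[
P_Mb(t)=b_1+b_2+\int_0^te^{-it'D}(F_1+F_2+F_3)(t')\,dt'+e^{-itD}(\Theta_1+\Theta_2)(t),
\]
where $b_1,b_2$ do not depend on $t$ and
\begin{gather*}
\|b_1\|_1+\|F_1\|_1\la m^{\frac52}M^{-\frac32},\qquad \|b_2\|_2+\|F_2\|_2\la m,\qquad \sup_{|r|\le T}\|e^{irD}F_3\|_\infty\la(mM)^{\frac12},\\
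\|\Theta_1\|_1\la m^2M^{-3},\qquad \|\Theta_2\|_2\la m^{-1},\qquad \|\Theta_2\|_\infty\la m^{\frac12}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $z=\dt u+iHu=-i\ld(\Xi+\Upsilon)$. For each pair $(L_1,L_2)$, integration by parts in $r$ gives
\[
e^{-itD}\cR(0;u,u)=e^{-itD}\big[\bar\cR(u,u)+\Theta(z,u)+\Theta(u,z)\big]-\dt\big(e^{-itD}\Theta(u,u)\big).
\]
Insert $u=g+h$. Since $\ell M\les1$, the factor $e^{-irD}$ is harmless in every $L^q$. We estimate the free evolutions of $g$ and $\Xi$ in $L^\infty$ by \eqref{good}, and those of $h$ and $\Upsilon$ in $L^2$ by \eqref{st1}. The balanced terms $\bar\cR(g,g)$, $\Theta(\Xi,g)$ and $\Theta(g,\Xi)$ make up $F_3=-\ld F^{\rm th}_M$. The others, with the arguments in either order, are bounded as follows.
\[
\begin{array}{c|c|c|c|c}
\text{term}&\text{norm}&\text{balanced pair}&\text{unbalanced pair}&\text{part of}\\ \hline
\bar\cR(g,h)&L^2&m^{3/2}L^{-1/2}&0&F_2\\
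\bar\cR(h,h)&L^1&m^3L^{-2}&0&F_1\\
\Theta(\Xi,g)&L^2&\text{in }F_3&M^{-1/2}&F_2\\
\Theta(\Xi,h)&L^2&\ell m^{3/2}&m^{1/2}M^{-1}&F_2\\
\Theta(\Upsilon,g)&L^2&\ell m^2L&m^2M^{-1}&F_2\\
\Theta(\Upsilon,h)&L^1&\ell m^{7/2}L^{-1/2}&m^{5/2}M^{-3/2}&F_1\\
\Theta(g,g)&L^\infty&\ell L&M^{-1}&\Theta_2\\
\Theta(g,h)&L^2&\ell m^{3/2}L^{-1/2}&m^{1/2}M^{-3/2}&\Theta_2\\
\Theta(h,h)&L^1&\ell m^3L^{-2}&m^2M^{-3}&\Theta_1
\end{array}
\]
The balanced bounds decay in $L$ and are largest at $L\sim M$, where $\ell\sim(mM)^{-1}$. Summation gives the stated estimates; for $\Theta(g,h)$ in $L^\infty$ we use Bernstein's inequality. The terms $\Theta_1(0)$ and $\Theta_2(0)$ go into $b_1$ and $b_2$. The part of $P_Mb(0)$ coming from $|h|^2$ has $L^1$-norm $\la m^2M^{-2}$, and the rest has $L^2$-norm $\la1$.
\end{proof}

Apply the lemma at dyadic times of spacing $\sim(mM)^{-10}$. Use \eqref{st2} between these times, and also when $M<m$. For all $M$ and all $t\le\tau$, we obtain
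\begin{equation}\label{bsplit}
P_Mb=b'+b'',\qquad \|e^{itD}b'\|_\infty\la(mM)^{1/2},\qquad \|b''\|_2\la m^{5/2}.
\end{equation}
By Lemma \ref{op}(i), it follows that
\begin{equation}\label{phiX}
\|P_M\phi\|_X\la(m/M)^{1/2}+m^{7/2}M^{-1/2}.
\end{equation}
If $w^0$ is typical, then
\begin{equation}\label{wX}
\|P_Mw\|_X\la m^2\min\big(1,(m/M)^{1/10}\big).
\end{equation}
For $M\ge m^{7/2}$ this follows from \eqref{GM} and \eqref{phiX}. For smaller $M$, write $w=g'+\tilde h$. Lemma \ref{op}(i) bounds the first part by $M^{1/2}$, and the second by $\min(m^{3/2}M^{1/2},\,m^{5/2}M^{-1/2})$.

\subsection{Proof of the entropy bound}\label{ss:ent}

\begin{proof}[Proof of Proposition \ref{entropy}]
\textbf{Step 1: general precision.} By \eqref{phiX} we may discard all $M\ge(m/\dl)^{10}$. Logarithmically many frequencies remain, and we treat them separately. Choose
\[
\nu\sim\min\big(M^{-1},(\dl/m^3M)^{1/2}\big),
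\]
and let $b^\nu\in\mathbb B_M$ agree with $P_Mb$ at the grid times $t_i\le\tau$ and be constant afterwards. On $[t_i,t_{i+1})$,
\[
P_M\phi-\cW b^\nu=-\ld\int_{t_i}^tD^{-1}\sin((t-t')D)P_M\varrho_N\,dt' .
\]
By \eqref{st2}, this has $X$-norm $\la\nu^2m^3M\les\dl$. So it suffices to cover $b^\nu$.

For every $M$, \eqref{st2} places $b^\nu$ in the set of Lemma \ref{code}(ii) with $R\la m+M$. For $M\le m$, the entropy is therefore
\begin{equation}\label{e0}
\la mM^2\dl^{-1}.
\end{equation}
For $M\ge m$, we split $b^\nu$ into three parts according to Lemma \ref{struct}.

The part coming from $b_1,F_1,\Theta_1$ lies in the set of Lemma \ref{code}(ii) with
\[
R\la m^{5/2}M^{-3/2}+\nu^{-1}m^2M^{-3}\les m^{5/2}M^{-3/2}\dl^{-1/2}.
\]
The part coming from $b_2,F_2$ has Euclidean norm $\la m$. The entropy of these two parts is
\begin{equation}\label{e1}
\la m^{5/2}G_M\dl^{-3/2}+m^2G_M^2\dl^{-2}.
\end{equation}

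The part coming from $F_3,\Theta_2$ generates a field with $L^\infty$-norm $\la(m/M)^{1/2}$. We discard it if $M\ge m\dl^{-2}$. Otherwise, its squared Euclidean norm is $\la mM+\nu^{-1}m^{-2}\les mM+M^{1/2}\dl^{-1/2}$, and its entropy is
\[
\la(mM+M^{1/2}\dl^{-1/2})G_M^2\dl^{-2}\les\big(m^3+\min(m^2\dl^{-2},m^{11/3}\dl^{-4/3})\big)\dl^{-2}+m^{3/2}\dl^{-7/2}.
\]
The minimum is at most $m^3\dl^{-8/5}$, and $G_M\les m^{1/2}$. This proves (i).

\smallskip
\textbf{Step 2: the singular set.} From now on $\dl=m^{-\gamma/10}$. For $M<m^{1-\gamma}$ and $M>m^{1+\gamma}$, the bounds \eqref{e0} and \eqref{e1} are $\la m^{3-\gamma/3}$, and the third part is discarded. Only the frequencies $m^{1-\gamma}\le M\le m^{1+\gamma}$ remain. For them we take the common spacing $\nu\sim m^{-2-2\gamma}$. We obtain a gain by using that particles move freely away from the places where $w$ is large.

Let $K=m^{1+20\kappa}$. Divide $[0,T]$ into dyadic windows $\cI$ of length $\ell_1\sim m^{-2+\kappa}$, and set
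\[
\Sigma_\cI=\big\{x:\ |P_{\le K}w(t,x)|>m^{2-2\kappa}\ \text{for some }t\in\cI\cap[0,\tau]\big\}.
\]
On a window, $P_{\le K}w$ varies by $\la\ell_1K^{3/2}m^{3/2}\ll m^{2-2\kappa}$. At the left endpoint, $\|P_{\le K}g'\|_\infty\le m$ and $\|P_{\le K}\tilde h\|_6\la m^{3/2}$. By the Plancherel--P\'olya inequality, a $K^{-1}$-separated subset of $\Sigma_\cI$ therefore has $\la K^3m^9/m^{12-12\kappa}=m^{72\kappa}$ points.

Put $r=m^{-3/4}$. Cover $\Sigma_\cI$ by that many balls of radius $r/2$, centered on a fixed grid of mesh $\sim m^{-1}$. Let $\Sigma'_\cI$ be the union of the concentric balls of radius $r$, and let $\Sigma'=\bigcup_\cI\cI\times\Sigma'_\cI$. The number of possible sets $\Sigma'$ has logarithm $\la m^{2+72\kappa}$. We fix one of them.

\smallskip
\textbf{Step 3: covering the critical frequencies.} Let $K_1=8m^{1+\gamma}$ and $\Pi=P_{\le m^{6/5}}$. For a field $\eta$, put $\eta'=P_{\le K_1}((1-\ind_{\Sigma'})\eta)$ and
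\[
\|\eta\|_*=m^{-\kappa/4}\|\eta\|_{L^\infty}+m^{-1-\kappa}\|\dt\eta\|_{L^\infty}+\ell_1^{-1}\sup_{\cI}\sup_{I\subset\cI}\|A_{\eta'}(I)\|+\|A_{\eta'}(1-\Pi)\|_X .
\]
We claim that
\[
\E\|\cW\xi\|_*\la m^{1/2-\kappa/4+C\gamma}.
\]
The first two terms are covered by Lemma \ref{gauss}. For the last two, work on one window and with one dyadic level of $\xi$. Each Gaussian free wave in that level can be frozen in time, with an $L^\infty$ error $\la\ell_1M^{3/2}\le m^{-1/4}$. The map $\eta\mapsto\eta'$ is a contraction on $L^2$. The resulting static fields therefore have frequencies $\les K_1$ and covariance $\les m^{-2+2\gamma}$. By comparison of covariances, Lemma \ref{gauss} with $\iota=0$ bounds the two terms by $m^{1/2-\kappa/2+C\gamma}$ and $m^{2/5+C\gamma}$. This proves the claim.

Apply Lemma \ref{code}(ii) with $R\la m+M$. The sum of the fields $\cW b^\nu$ over the critical frequencies equals an element of a set of log-cardinality at most $m^{3-\kappa/8}$, plus a remainder $\eta$ with $\|\eta\|_*\la\dl$. Write
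\[
\eta=\eta'+P_{\le K_1}(\ind_{\Sigma'}\eta).
\]
Between grid times, $\eta$ is $m^{1+2\kappa}$-Lipschitz. So $\ind_{\Sigma'}\eta$ is determined up to $O(\dl)$ in $L^\infty$ by rounded values on cells of side $m^{-1-3\kappa}$ and duration $\nu$. There are $\la m^{11/4+82\kappa}$ such cells.

Collecting all choices, we have found a deterministic set of at most $\exp(m^{3-\gamma/4})$ functions $\tilde\phi$, one of which satisfies $\|\phi-\eta'-\tilde\phi\|_X\la\dl$. By \eqref{young}, it remains to show that $\|V_w-V_{w-\eta'}\|\la\dl$.

\smallskip
\textbf{Step 4: removing $\eta'$.} Put $w_\theta=w-\theta\eta'$ and $V=V_{w_\theta}$ for $0\le\theta\le1$. Differentiating in $\theta$, we must bound $\int V^*\pi_N\,dA_{\eta'}\,\pi_NV$. By \eqref{young} and the last term of $\|\cdot\|_*$, we may replace $A_{\eta'}$ by $\Pi A_{\eta'}\Pi$.

On a window $\cI$, let $B(t)=\Pi A_{\eta'}([\min\cI,t])\Pi$. Then $\|B\|\la\ell_1\dl$ and $\|\dt B\|\la m^2\ell_1\dl$. Integration by parts gives
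\[
\int V^*\,dB\,V=V^*BV\Big|+i\ld\int V^*\big[B,\ \pi_N\,dA_{w_\theta}\pi_N\big]V .
\]
The boundary term is $\la\ell_1\dl$. We split $w_\theta$ at the frequency $K$.

For the high part, \eqref{wX} gives $\|(1-P_{\le K})w_\theta\|_X\la m^{2-2\kappa}$. Young's estimate on $O(m^\kappa)$ intervals of length $m^{-2}$ bounds its contribution by $m^{-\kappa}\ell_1\dl$.

For the low part we need to bound $(P_{\le K}w_\theta)S(t)B(t)$, where
\[
S(t)B(t)=\int_{\min\cI}^tS(t-t')\Pi\,\eta'(t')\,S(t')\Pi\,dt' .
\]
Within distance $r/4$ of $\Sigma_\cI$ we have $\eta'=O(m^{-100})$, because $K_1r\ge m^{1/4}$. Beyond distance $r/4$, the kernel of $S(t-t')\Pi$ is $O(m^{-100})$ by nonstationary phase, because $m^{6/5}\ell_1\ll r$. Hence $\ind_{\Sigma_\cI}S(t)B(t)=O(m^{-50})$. Off $\Sigma_\cI$ we have $|P_{\le K}w_\theta|\les m^{2-2\kappa}$. The low part therefore contributes $\la\ell_1m^{2-2\kappa}\cdot\ell_1\dl\les m^{-\kappa}\ell_1\dl$.

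Summing over the $T/\ell_1$ windows proves (ii).
\end{proof}

\section{Convergence of the truncated dynamics and invariance of the Gibbs measure}\label{S4}

In this section $m$ is fixed, and constants may depend on $m$ and on $\xi$. Propagators are untruncated unless stated otherwise. Let $\cK$ be the closure in $C^1([0,T];\mathcal D')$ of the set of all $\phi$ arising from admissible solutions on $[0,T]$. It is deterministic and compact. Let $\cK'$ be the set of convex combinations of two elements of $\cK$.

By Lemma \ref{gauss}, \eqref{bsplit} and \eqref{phiX}, almost surely every $w\in w^0+\cK'$ satisfies
\begin{equation}\label{class}
\|A_{P_Mw}\|_{C^\alpha}\les M^{-1/7},\qquad \|P_Mw\|_{L^\infty}+M^{-1}\|\dt P_Mw\|_{L^\infty}\la M^{1/2}.
\end{equation}
The map $A_w\mapsto V_w$ is Lipschitz in $C^\alpha$ on bounded sets. By Proposition \ref{entropy}(i), the family $\{V_w\}$ therefore has entropy $\la\dl^{-18/5}$ in $C^\alpha$. The same statements hold for the potentials $P_{\le J}w$, which are averages of translates of $w$.

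Put $\beta=10^{-3}$, $s_0=\frac12-\frac\beta8$, and
\[
\|f\|_Y=\sup_t\big(\|f\|_{H^{s_0}}+\|\dt f\|_{H^{s_0-1}}\big).
\]
By \eqref{bsplit}, $\cK$ is bounded in $Y$. For $I=[t_0,t_1]$ and real $\sigma,\eta$, define the operator
\[
\mathsf B=i\iint_{t_0<t'<t<t_1}\big[(V_w^*\,dA_\sigma V_w)(t'),\ (V_w^*P_{\le K}\,dA_\eta P_{\le K}V_w)(t)\big].
\]
If $\sigma$ vanishes before $t_0$, then $\ld\mathsf B$ is the derivative of $\int_IV_w^*P_{\le K}\,dA_\eta P_{\le K}V_w$ with respect to $w$, in the direction $\sigma$.

\begin{proposition}\label{lip}
Almost surely the following holds. For all $w\in w^0+\cK'$, all $K$ and $I$, and all mean-zero $\sigma,\eta$ with finitely many spatial frequencies,
\[
\sum_{L,L'}\big|\jb{\mathsf BP_Lu_0,P_{L'}u_0}\big|\les|I|^{1/5}\|\sigma\|_Y\|\eta\|_Y .
\]
\end{proposition}

We first deduce the main theorem, and prove the proposition in Subsections \ref{ss:high} and \ref{ss:low}.

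We will use a bound on the leakage to high frequencies. Consider the Sobolev weight $\omega(K)=\min(\jb{K/L}^{1/\ep},K^{1/2-C\ep})$, with $C$ large. The operators $A_w$ are $C^\alpha$ on the corresponding space, uniformly in $L$. Indeed, the blocks of $A_{P_Mw}$ that do not increase the frequency by more than a constant factor are controlled by \eqref{class}. The other blocks have output frequency $\sim M$, and are $\la M^{-1/2}$ by Lemma \ref{op}(ii). Young's theory then shows that $V_w$ is $C^\alpha$ on this space. In particular,
\begin{equation}\label{leak}
\|(1-P_{\le K})V_wP_L\|_{C^\alpha}\la K^{-1/2}\qquad\text{for }K\ge L^{1+\ep}.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
By time reversal it suffices to construct the solution for $t\ge0$.

\smallskip
\textbf{Step 1: limit points.} Fix $\xi$ outside a null set, and suppose that $\xi\in\Omega_{N,m}$ along a sequence $N\to\infty$. Denote the corresponding solutions by $(u^N,w^N)$. Along a subsequence, $\phi^N\to\phi\in\cK$. Put $w=w^0+\phi$. The tails in \eqref{class} are uniform, so $A_{w^N}\to A_w$ in $C^\alpha$.

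The weighted bound above shows that $V_wP_Lu_0$ and $\int dA_wV_wP_Lu_0$ lie in $C^\alpha H^{1/4}$. Duhamel's formula then shows that the truncated evolutions of $P_Lu_0$ converge to $V_wP_Lu_0$ in $C_tL^2$. By \eqref{tail}, each Fourier coefficient of $u^N$ converges uniformly in time to that of
\[
u=\sum_LS(t)V_w(t)P_Lu_0 .
\]
By \eqref{st3}, the nonzero Fourier coefficients of $\varrho_N(u^N)$ converge in $L^1_t$ to those of $\lim_K|P_{\le K}u|^2$. The zero coefficient is conserved and converges to $\int\varrho(u_0)$. So $\phi$ solves the wave equation with this source, and with data $(-\ld H^{-1}\varrho(u_0),0)$.

\smallskip
\textbf{Step 2: uniqueness.} Let $\phi,\phi'$ be two such limits and put $\sigma=\phi-\phi'$. It has mean zero and zero initial data. Suppose that it vanishes on $[0,t_0]$. By duality, the $H^{s_0}\times H^{s_0-1}$ norm of $(\sigma,\dt\sigma)(t_1)$ is bounded by a constant times the supremum of
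\[
\Big|\lim_{K\to\infty}\int_{t_0}^{t_1}\!\!\int\eta\,\big(|P_{\le K}u|^2-|P_{\le K}u'|^2\big)\,dx\,dt\Big| .
\]
The supremum runs over mean-zero free waves $\eta$ with finitely many frequencies and unit norm in $H^{1-s_0}\times H^{-s_0}$. Since $1-s_0>s_0$, these satisfy $\|\eta\|_Y\les1$.

For fixed $K$, truncate the series defining $u$ and $u'$, and integrate the derivative $\ld\mathsf B$ along the segment from $w'$ to $w$. Proposition \ref{lip} applies to $\sigma$ by approximation, since $A_{P_{\le J}\sigma}\to A_\sigma$ in $C^\alpha$. We obtain
\[
\|\sigma\|_{Y([0,t_1])}\les(t_1-t_0)^{1/5}\|\sigma\|_{Y([0,t_1])}.
\]
So $\sigma$ vanishes on a longer interval, by an increment independent of $t_0$. Hence $\sigma=0$ on $[0,T]$, and $u=u'$.

\smallskip
\textbf{Step 3: convergence and growth.} On $\Omega_{N,m}$, Lemma \ref{static} gives $\|P_Ku^N\|_2\la(mK)^{1/2}$ at dyadic times of spacing $\sim(mK)^{-10}$. The equation extends this to all times. With \eqref{bsplit} and the bounds on $w^0$, we obtain
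\begin{equation}\label{growth}
\sup_{t\le T}\|(u^N,w^N,\dt w^N)\|_{\mathcal H^{s'}}\le m^C
\end{equation}
for a fixed $s'\in(s,-\frac12)$, provided that $\ep$ is small in terms of $s$.

Let $d_{N,N'}$ be the distance between two truncated solutions in $C([0,T];\mathcal H^s)$. Steps 1 and 2 and \eqref{growth} show that
\[
\ind_{\Omega_{N,m}\cap\Omega_{N',m}}\,d_{N,N'}\longrightarrow0\qquad\text{almost surely as }N,N'\to\infty .
\]
As $m$ is arbitrary, the solutions are Cauchy in probability on every bounded time interval. The limit satisfies \eqref{growth} on $[0,m^\ep]$ with probability $1-O(1/m)$. The Borel--Cantelli lemma along dyadic $m$ proves (ii).

\smallskip
\textbf{Step 4: the equation and invariance.} We use the following consequence of \eqref{ac} and Lusin's theorem. If $F_N\to F$ in $\muu$-measure and $\Psi^N_t\to\Psi_t$ in probability, then $F_N\circ\Psi^N_t\to F\circ\Psi_t$ in probability. The same statement holds for the $u$-component alone.

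Applied to the $u$-component, it gives $\varrho_N(u^N(t))\to\varrho(u(t))$. Hence $\Psi^N_t$ does converge, with limit $\Psi_t=\cT^{-1}\Phi_t\cT$.

The function $\pi_N(\pi_Nw\,\pi_Nu)\circ\cT_N$ converges in $\muu$-measure in $H^{-2}$. It is the sum of a second-order chaos and a product of factors converging in $\mathcal C^{1-\ep}$ and $\mathcal C^{-1/2-\ep}$. So both nonlinearities converge in probability at each fixed time. On $\Omega_{N,m}$ they are bounded in $L^p_tH^{-2}$ by Lemma \ref{static}. Their time integrals therefore converge, which completes the proof of (i).

Taking $F_N=\Psi^N_{t'}$ gives the group property. Taking $F_N=\int\varrho_N$ gives conservation of mass. Finally, for bounded $F\ge0$, invariance of the truncated measure reads
\[
\int F(\Psi^N_t)\,e^{\ld^2(Q_N-Q_N\circ\Psi^N_t)/2}\,d\muu=\int F\,d\muu .
\]
Fatou's lemma yields $(\Phi_t)_\#\rhoo\le\rhoo$. The same holds for $-t$, so that
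\[
\rhoo=(\Phi_t)_\#(\Phi_{-t})_\#\rhoo\le(\Phi_t)_\#\rhoo\le\rhoo .
\]
This proves (iii). \qed

\subsection{High-frequency potentials}\label{ss:high}
The next lemma reduces Proposition \ref{lip} to potentials of low frequency.

\begin{lemma}\label{kato}
Let $\mathsf V=V_w-V_{P_{\le J}w}$, or let $\mathsf V=V_w$ and $J=1$. Almost surely, uniformly in $w\in w^0+\cK'$, in $J,L,M$, in $K\le\infty$, and in mean-zero $f$ with $\|f\|_Y\le1$,
\[
\Big\|\int_0^\cdot dA_{P_Mf}\,P_{\le K}\mathsf VP_Lu_0\Big\|_{C^\alpha L^2}\les L^{C\ep}(MJ)^{-c_1},\qquad c_1=10^{-4}.
\]
\end{lemma}

\begin{proof}
Put $\Lambda=MJ$ and $K_0=L^{1+\ep}\Lambda^\beta$. We have
\[
\|\mathsf V\|_{C^\alpha}\les J^{-1/7},\qquad \|A_{P_Mf}\|_{C^\alpha}\la M^{\beta/8},\qquad \|P_Lu_0\|_2\la L^{1/2}.
\]
By \eqref{leak}, the part of $\mathsf VP_Lu_0$ above frequency $K_0$ contributes $\la\Lambda^{\beta/8-\beta/2}$. So we may insert $P_{\le K_0}$.

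Suppose that $\Lambda\ge L^{100}$. If $J\ge\Lambda^{1/2}$, the three displayed bounds suffice. If $M\ge\Lambda^{1/2}$, Lemma \ref{op}(ii) and Bernstein's inequality give the bound $M^{-1}K_0^{3/2}L^{1/2}\le\Lambda^{-1/4}$.

Now let $\Lambda\le L^{100}$, and condition on $w^0$. For fixed $\mathsf V$, the supremum over $f$ of the quantity to be estimated is a seminorm of $u_0$. Its Lipschitz constant in the Cameron--Martin norm is $\la M^{\beta/8}L^{-1}$. Cover the family of the $\mathsf V$ at precision $L^{-15/28}$, with entropy $\la L^{27/14}$. The covering error, and the deviation from the mean over the whole net, are both
\[
\la M^{\beta/8}L^{-1/28}\le\Lambda^{\beta/8-1/2800}.
\]
This holds outside an event whose probability is summable in all parameters; only $O(\log L)$ values of $K$ matter. It remains to bound the mean for a fixed $\mathsf V$.

Let $z=P_{\le K_0}UP_Lu_0$, where $U$ is a fixed contraction. It is Gaussian, with frequencies $\les K_0$ and covariance $\les L^{-2}$. Let $|I|\le1/M$, and consider the Gaussian matrix $f\mapsto A_f(I)z$, acting on time-independent mean-zero $f$ with frequencies in the support of $P_M$. Put $M_0=\min(M,K_0)$. Its two variances are
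\[
\les L^{-2}K_0^2\big(|I|^2+|I|/M\big)\qquad\text{and}\qquad\les L^{-2}\big(M_0^2|I|^2+M_0|I|\big).
\]
For the first, fix the frequency $n\ne0$ of $f$ and sum over the frequency $k$ of $z$; the phase $2k\cdot n+|n|^2$ is affine in $k$. For the second, fix $k+n$ and use the first lattice count in the proof of Lemma \ref{gauss}. The matrix therefore has norm $\la\Lambda^\beta M_0^{-1/2}|I|^{1/2}$, with Gaussian tails.

For time-dependent $f$, we use
\[
A_f(I)=A_{f(\min I)}(I)+\int_IA_{\dt f(t)}([t,\max I])\,dt .
\]
Longer intervals are cut into pieces of length $1/M$. Since $M_0\ge M^{1/100}$, we obtain
\[
\sup_{\|f\|_Y\le1}\|A_{P_Mf}(I)z\|_2\la\Lambda^\beta M^{\beta/8-1/200}|I|^{1/2}\qquad\text{for all }I .
\]

Finally, for a dyadic interval $I$,
\[
\int_IdA\,\mathsf V=A(I)\mathsf V(\min I)+\sum_{I'\subset I}A(I'^+)\big(\mathsf V(\min I'^+)-\mathsf V(\min I')\big).
\]
Apply the preceding bound to the polynomially many terms with $|I'|\ge L^{-C}$, and the trivial bound to the others. The series converges because $\frac12+\alpha>1$. So the mean is $\la\Lambda^{9\beta/8}M^{-1/200}J^{-1/7}\le\Lambda^{-1/300}$. The Borel--Cantelli lemma finishes the proof.
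\end{proof}

\subsection{Low-frequency potentials}\label{ss:low}

\begin{proof}[Proof of Proposition \ref{lip}]
Assume $\|\sigma\|_Y,\|\eta\|_Y\le1$. Put $\bar L=\max(L,L')$ and $J=\bar L^\theta$, where $\theta$ is a small absolute constant. Each term of the commutator in $\jb{\mathsf BP_Lu_0,P_{L'}u_0}$ has, up to conjugation, the form
\[
\int_I\Big\langle V_w(t)\int_{t_0}^tV_w^*\,dZ_\sigma,\ P_{\le K}\,dZ_\eta(t)\Big\rangle ,
\]
where $Z_\sigma$ and $Z_\eta$ are sums over $M$ of the paths in Lemma \ref{kato}. By Young's estimate, this is $\les|I|\,\|Z_\sigma\|_{C^\alpha}\|Z_\eta\|_{C^\alpha}$. By Lemma \ref{kato} and \eqref{class}, replacing $w,\sigma,\eta$ by their projections under $P_{\le J}$ costs $|I|\bar L^{C\ep-c_1\theta}$. This is summable over $L,L'$.

From now on, the three fields have frequencies $\les J$ and $W^{1,\infty}_{t,x}$-norms $\les J^3$. Trivially $|\jb{\mathsf BP_Lu_0,P_{L'}u_0}|\la J^C|I|^2\bar L$. By interpolation with this bound, it suffices to prove
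\begin{equation}\label{flat}
\big|\jb{\mathsf BP_Lu_0,P_{L'}u_0}\big|\la J^C\bar L^{-1/2}.
\end{equation}
We estimate the centered form and its trace term separately.

\emph{The centered form.} The operators $P_{L'}\mathsf BP_L$ have norm $\les J^C$. At precision $\dl$, they have entropy $\les J^C\dl^{-1}\log(2\bar L/\dl)$. Indeed, the fields are Lipschitz paths in dimension $O(J^3)$. Only logarithmically many $K$ matter, because the $H^1$ estimate gives $\|(1-P_{\le K})V_wP_{\le\bar L}\|\les J^C\bar L/K$.

We chain through the precisions $2^{-j}\ge\bar L^{-3}$. After conjugation by $H^{-1/2}$, an increment at level $j$ has Hilbert--Schmidt norm $\les J^C2^{-j}\bar L^{-1/2}$ and operator norm $\les J^C2^{-j}\bar L^{-1}$. The tail bound for quadratic forms, with $r\sim J^C2^j\log2\bar L$, bounds the centered form uniformly by
\[
\la J^C\sum_j2^{-j}\big(2^{j/2}\bar L^{-1/2}+2^j\bar L^{-1}\big)\la J^C\bar L^{-1/2}.
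\]
The exceptional probabilities are summable in $L,L'$.

\emph{The trace term.} It equals $\tr(\mathsf C\mathsf B)$, where $\mathsf C=P_LP_{L'}H^{-1}$, and it vanishes unless $L\sim L'$. Let $U=SV_w$, and put
\[
\sigma_{t'}=U(t')^*\sigma(t')U(t'),\qquad \mathsf H_{t'}=\int_{t'}^{t_1}V_w^*P_{\le K}\,dA_\eta P_{\le K}V_w .
\]
Then $\tr(\mathsf C\mathsf B)=i\int_I\tr([\mathsf C,\sigma_{t'}]\mathsf H_{t'})\,dt'$.

The symbol of $\mathsf C$ has gradient $O(L^{-3})$. Its commutators with $w$ and $\sigma$ therefore have Hilbert--Schmidt norm $\les J^CL^{-3/2}$. By Duhamel's formula, so does $[\mathsf C,\sigma_{t'}]$. With $\Pi'=P_{\le4L}$ we have $(1-\Pi')[\mathsf C,\sigma_{t'}](1-\Pi')=0$. Hence
\[
\big|\tr([\mathsf C,\sigma_{t'}]\mathsf H_{t'})\big|\les J^CL^{-3/2}\|\mathsf H_{t'}\Pi'\|_{HS}.
\]

Let $W=1+H/L^2$. Since $\|[W,w]W^{-1}\|\les J^C/L\les1$, Gronwall's inequality gives $\|WV_w\Pi'\|+\|W\dt V_w\Pi'\|\les J^C$. Moreover, since $\eta$ has mean zero, integration by parts in time gives, for every interval $I'$,
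\[
\|A_\eta(I')W^{-1}\|_{HS}^2\les J^C\sum_{0<|n|\les J}\ \sum_k\jb{k/L}^{-4}\jb{2k\cdot n+|n|^2}^{-2}\les J^CL^2 .
\]
Integrating by parts in the definition of $\mathsf H_{t'}$, we conclude that $\|\mathsf H_{t'}\Pi'\|_{HS}\les J^CL$. Thus $|\tr(\mathsf C\mathsf B)|\les J^CL^{-1/2}$. This proves \eqref{flat}, and with it the proposition.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B93} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.
\bibitem{B94a} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.
\bibitem{B94b} J.~Bourgain, \emph{On the Cauchy and invariant measure problem for the periodic Zakharov system}, Duke Math. J. 76 (1994), 175--202.
\bibitem{B97} J.~Bourgain, \emph{Invariant measures for the Gross--Piatevskii equation}, J. Math. Pures Appl. 76 (1997), 649--702.
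\bibitem{Br} B.~Bringmann, \emph{Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: dynamics}, J. Eur. Math. Soc. 26 (2024), 1933--2089.
\bibitem{BDNY} B.~Bringmann, Y.~Deng, A.~Nahmod, H.~Yue, \emph{Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation}, Invent. Math. 236 (2024), 1133--1411.
\bibitem{BT} N.~Burq, N.~Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014), 1--30.
\bibitem{CG} K.~Chouk, M.~Gubinelli, \emph{Nonlinear PDEs with modulated dispersion I}, Comm. Partial Differential Equations 40 (2015), 2047--2081.
\bibitem{CHT} J.~Colliander, J.~Holmer, N.~Tzirakis, \emph{Low regularity global well-posedness for the Zakharov and Klein--Gordon--Schr\"odinger systems}, Trans. Amer. Math. Soc. 360 (2008), 4619--4638.
\bibitem{CO} J.~Colliander, T.~Oh, \emph{Almost sure well-posedness of the cubic nonlinear Schr\"odinger equation below $L^2(\T)$}, Duke Math. J. 161 (2012), 367--414.
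\bibitem{DNY} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Invariant Gibbs measure and global strong solutions for the Hartree NLS equation in dimension three}, J. Math. Phys. 62 (2021), 031514.
\bibitem{FH} P.~Friz, M.~Hairer, \emph{A course on rough paths}, 2nd ed., Springer, 2020.
\bibitem{LRS} J.~Lebowitz, H.~Rose, E.~Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988), 657--687.
\bibitem{LT} M.~Ledoux, M.~Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.
\bibitem{LS} M.~Lewin, J.~Sabin, \emph{The Hartree equation for infinitely many particles I}, Comm. Math. Phys. 334 (2015), 117--170.
\bibitem{Ma} B.~Maurey, \emph{Some deviation inequalities}, Geom. Funct. Anal. 1 (1991), 188--197.
\bibitem{OOT1} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity}, Mem. Amer. Math. Soc. (2024); arXiv:2009.03251.
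\bibitem{OOT2} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Stochastic quantization of the $\Phi^3_3$-model}, Mem. Eur. Math. Soc. 16 (2025).
\bibitem{Pe} H.~Pecher, \emph{Some new well-posedness results for the Klein--Gordon--Schr\"odinger system}, arXiv:1106.2116.
\bibitem{SU} T.~Sagawa, M.~Ueda, \emph{Second law of thermodynamics with discrete quantum feedback control}, Phys. Rev. Lett. 100 (2008), 080403.
\bibitem{S1} K.~Seong, \emph{Invariant Gibbs dynamics for the two-dimensional Zakharov--Yukawa system}, arXiv:2111.11195.
\bibitem{S2} K.~Seong, \emph{Phase transition of singular Gibbs measures for three-dimensional Schr\"odinger-wave system}, arXiv:2306.17013.
\bibitem{Tr} J.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012), 389--434.
\bibitem{Ve} R.~Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.
\end{thebibliography}
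\end{document}
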